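# Scattering for the radial defocusing wave equation in the critical Sobolev space, above and below the conformal power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing energy-subcritical wave equation with large radial data in the scaling-critical Sobolev space. In every dimension $d\ge4$ we prove global existence and scattering, with polynomial bounds, for all powers between the conformal and the energy-critical one. In every dimension $d\geq 3$ the same holds in a range below the conformal power, and global existence holds for all subconformal powers above $1+4/d$ and the Strauss exponent. In three dimensions, two angular derivatives can replace radial symmetry. The proof combines Bringmann's interaction flux estimate with a scale-invariant weighted energy and a splitting of the nonlinearity by amplitude.

## 1. Introduction

This paper concerns real-valued solutions of
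$$
\Box u+|u|^{p-1}u=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\qquad \Box=\partial_t^2-\Delta, \tag{1.1}
$$
on $\mathbb R^{1+d}$, $d\ge3$. Put
$$
\alpha=\frac2{p-1},\qquad s=\frac d2-\alpha,\qquad \mathcal H^\sigma=\dot H^\sigma(\mathbb R^d)\times\dot H^{\sigma-1}(\mathbb R^d).
$$
The rescaling $u\mapsto\lambda^\alpha u(\lambda t,\lambda x)$ preserves the equation and the norm of $\mathcal H^s$. The conformal power $p=1+\frac4{d-1}$ corresponds to $s=\frac12$, and the energy-critical power $p=1+\frac4{d-2}$ to $s=1$.

Lindblad and Sogge [17] developed the small data theory for $s\ge\frac12$. It is conjectured that for $\frac12\le s<1$ all data in $\mathcal H^s$ give global solutions that scatter. The difficulty is that such data generally have infinite energy, and no known conservation law controls the critical norm.

If the critical norm is assumed to stay bounded, scattering was proved in various cases in [20, 8, 19, 9]. For radial data, Dodson removed this assumption when $d=3$ and $3\le p<5$ [5, 6], and at the conformal power when $d\ge4$ [7]. Related global existence results outside a ball appear in [16, 23]. We know of no unconditional large data result in $\mathcal H^s$ for the other subcritical powers when $d\ge4$, or for any subconformal power.

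Two thresholds matter below the conformal power. Let $p_S$ be the Strauss exponent, the positive root of $(d-1)p^2-(d+1)p-2$. Then
$$
\begin{aligned}
s>\max\Big(0,\frac12-\frac1p\Big)&\iff p>p_0:=\max\Big(1+\frac4d,\ p_S\Big),\\
s>\frac12-\frac1{p+1}&\iff p>p_1:=\frac{1+\sqrt{d^2+4d-4}}{d-1}.
\end{aligned}
$$
We have $p_0<p_1<1+\frac4{d-1}$. For $p<p_0$, radial elements of $\dot H^s$ need not lie in $L^p_{\rm loc}$. For $p>p_0$, small critical data with radial symmetry or angular regularity are treated in low dimensions in [21, 10, 12]. For $p>p_1$, Yang [24] proved scattering for large data of finite weighted energy, without symmetry.

Throughout the paper we assume
$$
d\ge3,\qquad p_0<p<\min\Big(3,\ 1+\frac4{d-2}\Big). \tag{1.2}
$$
The condition $p<3$ is a restriction only for $d=3$, where it omits exactly Dodson's range.

Let $r=|x|$ and $d\mu=r^{-2}\,dt\,dr$. We fix an exponent $m$ as follows. Set $m=\max(2,p)$ if $s<\frac12$ and $m=p+1$ if $s=\frac12$. If $s>\frac12$, choose $m$ with $\max(2,\frac{2p}{3-2s})<m<2p$.

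**Definition 1.1.** A radial *solution* on an interval $I$ is a function $u$ such that $(u,\partial_tu)\in C(I;\mathcal H^s)$, $r^\alpha u\in L^m(\mu)$ on compact subintervals, and Duhamel's formula holds. It *scatters* if it is asymptotic in $\mathcal H^s$ to free waves as $t\to\pm\infty$.

**Theorem 1.2 (Scattering).** *Assume (1.2) and $p>p_1$. For all radial $(u_0,u_1)\in\mathcal H^s$, equation (1.1) has a unique global solution. It scatters, and for some $C=C(d,p)$,*
$$
\sup_{t}\|(u,\partial_tu)(t)\|_{\mathcal H^s}+\|r^\alpha u\|_{L^m(\mu)}\le C\big(1+\|(u_0,u_1)\|_{\mathcal H^s}\big)^C. \tag{1.3}
$$

Together with [5, 6], this proves the radial case of the conjecture in every dimension $d\ge3$.

**Theorem 1.3 (Global existence).** *Let $d\geq3$ and $p_0<p\le p_1$. For all radial $(u_0,u_1)\in\mathcal H^s$, equation (1.1) has a unique global solution. For each $\epsilon>0$,*
$$
\int_{|t|\le T}|r^\alpha u|^m\,d\mu\le C(u_0,u_1,\epsilon)\,(1+T)^{(p+1)(\frac12-s)-1+\epsilon}. \tag{1.4}
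$$

**Theorem 1.4 (Data without symmetry).** *Let $d=3$ and $1+\sqrt2<p<3$. Suppose that $(1-\Delta_\omega)(u_0,u_1)\in\mathcal H^s$, where $\Delta_\omega$ is the spherical Laplacian. Then (1.1) has a global solution in $C(\mathbb R;\mathcal H^s)$, unique in the class described in Section 8. If $p>\frac{1+\sqrt{17}}2$, it scatters.*

We do not prove scattering for $p\le p_1$.

Let us describe the argument. Write $u=F+v$, and think of $F$ for now as the free evolution of the data. We apply to $v$ the multiplier $r^\gamma(\partial_t+\partial_r)$ of Dafermos and Rodnianski [4], which Yang [24] used for (1.1). For $\gamma=2-2s$ the resulting estimate is scale invariant, and it is coercive exactly when $p>p_1$. Let $\Phi=r^\alpha|F|$ and $V=r^\alpha|v|$, and let $D$ be the normalized outgoing derivative of $v$. The estimate controls $\int(D^2+V^{p+1})\,d\mu$, up to the errors
$$
\int\Phi V^{p-1}D\,d\mu+\int\Phi^pD\,d\mu. \tag{1.5}
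$$

For the first error, Hölder's inequality asks for $\Phi\in L^{2(p+1)/(3-p)}(\mu)$. This holds when $s\ge\frac12$, but fails for every $p<3$ in three dimensions.

Here we use the interaction flux estimate introduced by Bringmann [2] for the energy-critical equation with random data. His idea is to integrate the flux through the cones $t\pm r=\tau$ against the squared profile of the rough wave. In our setting $\Phi\le r^{1/2}(h(t-r)+h(t+r))$, where $\|h\|_{L^2}$ is bounded by the critical norm. The weighted flux controls $D^2$ on outgoing cones and $V^{p+1}$ on incoming cones. Each half of $\Phi$ can therefore be paired with a different factor.

The second error in (1.5) may be infinite. We move into the equation for $F$ the part of the nonlinearity where $F$ is large and dominates $v$. This is a relative of the splittings in [15, 11, 5], with the division made pointwise in spacetime.

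**Outline.** Section 2 fixes notation. Sections 3 and 4 contain the linear estimates and the local theory. Section 5 proves the weighted energy and interaction flux estimates, and Section 6 constructs the splitting and bounds the error. The radial theorems are proved in Section 7, and Theorem 1.4 in Section 8.

## 2. Notation and preliminaries

Implicit constants depend only on $d$, $p$ and the exponents involved. We write $\mathcal N(u)=|u|^{p-1}u$ and
$$
\beta=\tfrac12-s,\qquad \gamma_c=2-2s\in(0,2),\qquad \delta=\tfrac{(d-1)(p-1)}2>1 .
$$
Then
$$
\alpha p=\alpha+2,\qquad \beta(p-1)=2-\delta,\qquad \gamma_c-\delta=(p+1)\beta-1. \tag{2.1}
$$
In particular, $\gamma_c<\delta$ if and only if $p>p_1$.

Let $d\omega$ be normalized measure on $S^{d-1}$, and set $d\mu_\gamma=r^{\gamma-\gamma_c}\,d\mu\,d\omega$. For a constant $c_d$,
$$
\|r^{\alpha+2}f\|_{L^2(\mu_\gamma)}^2=c_d\iint|x|^{\gamma+1}|f|^2\,dx\,dt. \tag{2.2}
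$$

Let $0<\sigma<1$. We call $\ell\in[2,\infty]$ *$\sigma$-admissible* if $\frac1\ell>\frac12-\sigma$. We call $k\in[1,2)$ *$\sigma$-dual* if $k'$ is $(1-\sigma)$-admissible, that is, if $\frac1k<\frac32-\sigma$. By (1.2) and the choice of $m$, the exponent $m$ is $s$-admissible and $m/p$ is $s$-dual. Fix also a finite $s$-admissible exponent $m_1>m$.

**Definition 2.1 ($Y$-norm).** For a function $\Phi(t,r)$, let $\|\Phi\|_Y$ be the infimum of $\|h\|_{L^2(\mathbb R)}$ over all $h\ge0$ with
$$
|\Phi(t,r)|\le r^{1/2}\big(h(t-r)+h(t+r)\big)\quad\text{a.e.}
$$

This norm is monotone and countably subadditive. If the $\Phi_i$ have disjoint supports, the choice $h=(\sum h_i^2)^{1/2}$ shows that
$$
\Big\|\sum_i\Phi_i\Big\|_Y\le\Big(\sum_i\|\Phi_i\|_Y^2\Big)^{1/2}. \tag{2.3}
$$
The same inequality holds in $L^\ell(\mu)$ for $\ell\ge2$.

## 3. In/out bounds for linear waves

The $L^\ell$ bounds in this section are known weighted Strichartz estimates; see [10]. We derive them together with the $Y$-bound, using Bessel asymptotics as in [22, 13, 2].

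**Lemma 3.1 (Free waves).** *Let $0<\sigma<1$ and let $\ell$ be $\sigma$-admissible. Every radial free wave $\phi$ satisfies*
$$
\|r^{\frac d2-\sigma}\phi\|_{L^\ell(\mu)}+\|r^{\frac d2-\sigma}\phi\|_Y\lesssim\|(\phi,\partial_t\phi)(0)\|_{\mathcal H^\sigma}.
$$

*Proof.* It suffices to treat $\phi=e^{it|\nabla|}f$. Put $j(x)=x^{1/2}J_{(d-2)/2}(x)$, and define $g$ on $\mathbb R$ by $\hat g(\lambda)=\lambda^{(d-1)/2}\hat f(\lambda)1_{\lambda>0}$. Then $\|g\|_{\dot H^\sigma(\mathbb R)}\sim\|f\|_{\dot H^\sigma}$ and
$$
r^{\frac{d-1}2}\phi(t,r)=\int_0^\infty e^{it\lambda}j(r\lambda)\hat g(\lambda)\,d\lambda .
$$
The expansions of the Bessel function at $0$ and $\infty$ give $j=e^{ix}a_++e^{-ix}a_-$ with $|a_\pm^{(n)}(x)|\lesssim_n\min(1,x)x^{-n}$. Here we use $\frac{d-1}2\ge1$.

Let $g=\sum_{N\in2^{\mathbb Z}}g_N$ be a Littlewood–Paley decomposition, and put $c_N=N^\sigma\|g_N\|_2$. After a smooth cutoff to $\lambda\sim N$, the multiplier $a_\pm(r\lambda)$ has a kernel bounded by $C\min(1,Nr)N\langle N\tau\rangle^{-2}$. With $h_N=N^{\sigma+1}\langle N\cdot\rangle^{-2}*|g_N|$, we obtain
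$$
\begin{aligned}
r^{\frac d2-\sigma}|\phi|&\lesssim r^{\frac12}\sum_N\min(1,Nr)(Nr)^{-\sigma}\big(h_N(t-r)+h_N(t+r)\big),\\
\|h_N\|_{L^q}&\lesssim N^{\frac12-\frac1q}c_N\qquad(2\le q\le\infty).
\end{aligned}\tag{3.1}
$$
Since $0<\sigma<1$, the coefficients have a sum bounded uniformly in $r$. The $Y$-bound follows with $h=C(\sum h_N^2)^{1/2}$.

We also get
$$
r^{-\frac1\ell}\|r^{\frac d2-\sigma}\phi(\cdot,r)\|_{L_t^\ell}\lesssim\sum_N\min(1,Nr)(Nr)^{\frac12-\frac1\ell-\sigma}c_N .
$$
The last exponent lies in $(-1,0)$. By Young's inequality, the $L^\ell(dr/r)$ norm of the right side is at most $C(\sum c_N^2)^{1/2}$. ∎

**Lemma 3.2 (Forced waves).** *Let $0<\sigma<1$, let $\ell$ be $\sigma$-admissible and let $k$ be $\sigma$-dual. If $y$ is radial and $\Box y=f$ on $[0,T]$, then*
$$
\|(y,\partial_ty)\|_{C_t\mathcal H^\sigma}+\|r^{\frac d2-\sigma}y\|_{L^\ell(\mu)\cap Y}\lesssim\|(y,\partial_ty)(0)\|_{\mathcal H^\sigma}+\|r^{\frac d2-\sigma+2}f\|_{L^k(\mu)},
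$$
*uniformly in $T$.*

*Proof.* We may assume that the data vanish and that the last norm equals one. For an interval $J$, consider the free wave
$$
\phi_J(t)=\int_J\frac{\sin((t-t')|\nabla|)}{|\nabla|}f(t')\,dt'.
$$
The symplectic form identifies $\mathcal H^{1-\sigma}$ with the dual of $\mathcal H^\sigma$. Up to a constant, the pairing of $\phi_J$ with a radial free wave $\phi$ is
$$
\int_{t\in J}\big(r^{\frac d2-\sigma+2}f\big)\big(r^{\frac d2-(1-\sigma)}\phi\big)\,d\mu .
$$
By Lemma 3.1, the $\mathcal H^\sigma$ norm of $\phi_J$ is bounded by the $L^k$ norm of the weighted forcing on $J$. This gives the bound in $C_t\mathcal H^\sigma$.

For the other norms we follow Christ and Kiselev [3]. Bisect $[0,T]$ repeatedly, so that the forcing has norm $2^{-n/k}$ on each of the $2^n$ intervals $J_{n,0},J_{n,1},\dots$ of generation $n$. Then
$$
y(t)=\sum_{n\ge1}\sum_i1_{J_{n,2i+1}}(t)\,\phi_{J_{n,2i}}(t),
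$$
with convergence in $\dot H^\sigma$. By Lemma 3.1 and (2.3), generation $n$ contributes $O(2^{n/2-n/k})$. This is summable because $k<2$. ∎

## 4. Local theory and a scattering criterion

Write $U=r^\alpha|u|$.

**Lemma 4.1 (Local well-posedness).** *Radial data in $\mathcal H^s$ have a unique maximal forward solution, on $[0,T_+)$.*

*(i) If $U\in L^m(\mu)$ on $[0,T_+)$, then $T_+=\infty$, the solution scatters forward in time, and its $\mathcal H^s$ norm is at most $C(\|(u_0,u_1)\|_{\mathcal H^s}+\|U\|_{L^m}^p)$.*

*(ii) Let $T<T_+$. All sufficiently close radial data have solutions on $[0,T]$, and $r^\alpha u\in L^m(\mu)$ depends continuously on the data.*

*Proof.* Since $\alpha p=\alpha+2$, Hölder's inequality gives
$$
\|r^{\alpha+2}(\mathcal N(u)-\mathcal N(u'))\|_{L^{m/p}}\lesssim(\|U\|_{L^m}+\|U'\|_{L^m})^{p-1}\|r^\alpha(u-u')\|_{L^m}.
$$
By Lemma 3.2, the Duhamel map is a contraction on any interval where the free evolution is small in this norm. Uniqueness and (ii) follow from the same estimate, after dividing time into intervals where $\|U\|_{L^m}$ is small.

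In (i), Lemma 3.2 shows that the Duhamel integral, pulled back by the free flow, converges in $\mathcal H^s$ as $t\to T_+$ and obeys the stated bound. This rules out $T_+<\infty$ and gives scattering. ∎

We refer to elements of $C_c^\infty\times C_c^\infty$ as *test data*. The next lemma is qualitative. Set $\sigma_*=\max(s,\frac12)$.

**Lemma 4.2 (Support and regularity).** *Let $u$ be a radial solution on $[0,T]$, and let $P$ be radial with $|P|\lesssim|u|^{p-1}$. Suppose that $y$ is radial, $r^\alpha y\in L^m(\mu)$, and $\Box y=Py$ with test data supported in $|x|\le R$. Then $y$ is supported in $|x|\le R+t$, and for some $\sigma_*$-dual exponent $k$,*
$$
r^{\frac d2-\sigma_*+2}Py\in L^k(\mu),\qquad r^{\frac d2-\sigma_*}y\in L^{2p}(\mu).
$$

*Proof.* Divide $[0,T]$ into intervals where $\|U\|_{L^m}$ is small. On each of them the Picard iteration for the linear equation converges to $y$. It preserves the support condition.

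If $s\ge\frac12$, take $k=m/p$. Otherwise put $\frac1k=\frac12+\frac{p-1}{2m}$ and $\frac1\ell=\frac12-\frac{p-1}{2m}$. These exponents are $\frac12$-dual and $\frac12$-admissible, and $\frac1k=\frac1\ell+\frac{p-1}m$. Hence the iteration also converges in the norm $\|r^{(d-1)/2}y\|_{L^\ell(\mu)}$ and in $C_t\mathcal H^{1/2}$.

In both cases $2p$ is $\sigma_*$-admissible, so Lemma 3.2 completes the proof. ∎

## 5. Weighted energy and interaction flux estimates

In this section $v$ need not be radial. Fix $0<\gamma<\min(2,\delta)$ and an interval $[0,T]$.

We call $v$ *$\gamma$-regular* if it has test data and there are smooth, compactly supported functions $v_n$ on $[0,T]\times\mathbb R^d$ with the same data such that
$$
v_n\to v\ \text{ in }L^{2p}(|x|^{\gamma+1}dx\,dt),\qquad \Box v_n\to\Box v\ \text{ in }L^2(|x|^{\gamma+1}dx\,dt).
$$
For radial $v$ we take the $v_n$ radial.

Put $G=\Box v+\mathcal N(v)$, $\psi=r^{(d-1)/2}v$, $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r$. The normalized quantities are
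$$
V=r^\beta|\psi|=r^\alpha|v|,\qquad D=r^{\beta+1}|L\psi|,\qquad\Theta=r^\beta|\nabla_\omega\psi|,\qquad\Gamma=r^{\alpha+2}|G| .
$$
We define the initial weighted energy, the Morawetz term and the flux term by
$$
\begin{aligned}
E_\gamma&=\int|x|^\gamma\big(|\nabla_{t,x}v|^2+|x|^{-2}v^2+|v|^{p+1}\big)(0,x)\,dx,\\
\mathcal M&=\int\big(D^2+\Theta^2+V^2+V^{p+1}\big)\,d\mu_\gamma,\\
\mathcal F&=\sup_{w\ge0,\ \|w\|_{L^1(\mathbb R)}\le1}\int r\big(w(t-r)D^2+w(t+r)V^{p+1}\big)\,d\mu_\gamma ,
\end{aligned}
$$
and we set $\mathcal B=\mathcal M+\mathcal F$.

**Proposition 5.1 (Weighted energy estimate).** *If $v$ is $\gamma$-regular, then, uniformly in $T$,*
$$
\mathcal B\lesssim E_\gamma+\int\Gamma D\,d\mu_\gamma<\infty. \tag{5.1}
$$
*If in addition $v$ is radial with zero data and $\gamma=\gamma_c<1$, then*
$$
\|V\|_{L^\infty}^2\lesssim\int\Gamma D\,d\mu. \tag{5.2}
$$

*Proof.* First let $v$ be smooth and compactly supported. With $\kappa=\frac{(d-1)(d-3)}4\ge0$,
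$$
\underline LL\psi+r^{-2}(\kappa-\Delta_\omega)\psi+r^{-\delta}\mathcal N(\psi)=r^{\frac{d-1}2}G .
$$
Multiplying by $2r^\gamma L\psi$ and integrating over the sphere gives
$$
\underline Le_1+Le_2+e_3=2r^{\gamma+\frac{d-1}2}\int G\,L\psi\,d\omega, \tag{5.3}
$$
where
$$
\begin{aligned}
e_1&=\int r^\gamma|L\psi|^2\,d\omega,\\
e_2&=\int \Big(r^{\gamma-2}\big(\kappa\psi^2+|\nabla_\omega\psi|^2\big)+\tfrac2{p+1}r^{\gamma-\delta}|\psi|^{p+1}\Big)d\omega,\\
e_3&=\int\Big(\gamma r^{\gamma-1}|L\psi|^2+(2-\gamma)r^{\gamma-3}\big(\kappa\psi^2+|\nabla_\omega\psi|^2\big)+\tfrac{2(\delta-\gamma)}{p+1}r^{\gamma-\delta-1}|\psi|^{p+1}\Big)d\omega .
\end{aligned}
$$
All three are nonnegative, and $e_1,e_2=O(r^\gamma)$ as $r\to0$.

Given $w\ge0$ with $\|w\|_1\le1$, let
$$
\chi(t,r)=1+\int_{t-r}^\infty w+\int_{t+r}^\infty w\in[1,3].
$$
Multiplying by $\chi$ amounts to integrating the flux identities on translated cones against $w$, as in [2]; compare also Alinhac's ghost weight [1]. We have $\underline L\chi=-2w(t-r)$ and $L\chi=-2w(t+r)$.

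Multiply (5.3) by $\chi$, integrate, and discard the nonnegative boundary term at $t=T$. This yields
$$
\iint\big(e_3+w(t-r)e_1+w(t+r)e_2\big)\,dr\,dt\lesssim E_\gamma+\int\Gamma D\,d\mu_\gamma .
$$
Now $d\mu_\gamma=r^{\gamma-3-2\beta}\,dt\,dr\,d\omega$ and $\beta(p-1)=2-\delta$. So the left side controls every term of $\mathcal B$, except possibly $\int V^2d\mu_\gamma$. For that term, integrate
$$
L(r^{\gamma-2}\psi^2)+(2-\gamma)r^{\gamma-3}\psi^2=2r^{\gamma-2}\psi L\psi
$$
and apply Cauchy–Schwarz to get $\int V^2d\mu_\gamma\lesssim E_\gamma+\int D^2d\mu_\gamma$. This proves (5.1).

For (5.2), let $w$ tend to a point mass. Then $\int r^\gamma|L\psi|^2dr\le\mathcal F$ along every outgoing ray. Such a ray starts on $\{t=0\}$ or on $\{r=0\}$, where $\psi=0$. Since $\gamma<1$, Cauchy–Schwarz gives $\psi^2\lesssim r^{1-\gamma}\mathcal F=r^{-2\beta}\mathcal F$, and (5.2) follows.

Now let $v$ be $\gamma$-regular. By (2.2), $\Gamma_n\to\Gamma$ in $L^2(\mu_\gamma)$. Apply the computation above, without the nonlinear term, to $v_n-v_{n'}$. It shows that $D_n,\Theta_n,V_n$ converge in $L^2(\mu_\gamma)$ to $D,\Theta,V$. Thus the right sides of (5.1) and (5.2) converge, and we pass to the limit on the left along an almost everywhere convergent subsequence. ∎

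**Corollary 5.2 (Interaction flux estimate).** *For every $\Phi(t,r)\ge0$,*
$$
\int\Phi\,V^{\frac{p+1}2}D\,d\mu_\gamma\le\|\Phi\|_Y\,\mathcal B .
$$

*Proof.* Let $h$ be as in Definition 2.1. By Cauchy–Schwarz, the integral is at most
$$
\Big(\int rh(t-r)^2D^2\Big)^{\frac12}\Big(\int V^{p+1}\Big)^{\frac12}+\Big(\int rh(t+r)^2V^{p+1}\Big)^{\frac12}\Big(\int D^2\Big)^{\frac12}.
$$
Taking $w=h^2/\|h\|_2^2$ bounds this by $2\|h\|_2(\mathcal F\mathcal M)^{1/2}\le\|h\|_2\mathcal B$. ∎

## 6. Splitting by amplitude and control of the error

Let $u$ be a radial solution on $[0,T]$ with test data. Write these data as a sum $(F_0,F_1)+(v_0,v_1)$ of radial test data, and fix $K\ge0$. For a function $F$, define the truncation
$$
u_F=\operatorname{sgn}(u)\min\big(|u|,\ 4(|F|-Kr^{-\alpha})_+\big).
$$
We determine $F$ and $v$ by
$$
\Box F+\mathcal N(u_F)=0,\qquad(F,\partial_tF)(0)=(F_0,F_1),\qquad v=u-F. \tag{6.1}
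$$
Observe that
$$
|\mathcal N(u_F)|\le|u|^p,\qquad|\mathcal N(u_F)-\mathcal N(u_{F'})|\lesssim|u|^{p-1}|F-F'| .
$$
Contraction on successive intervals where $\|U\|_{L^m}$ is small therefore solves (6.1) on all of $[0,T]$, with $\Phi:=r^\alpha|F|\in L^m(\mu)$. Moreover,
$$
\Box v=\mathcal N(u_F)-\mathcal N(u),\qquad|\Box v|\le|u|^p. \tag{6.2}
$$

**Lemma 6.1 (The regular component).** *The function $v$ is $\gamma$-regular whenever $\gamma\ge2-2\sigma_*$. If $K=0$ and $(v_0,v_1)$ is supported in $|x|\le R$, then $v$ is supported in $|x|\le R+t$.*

*Proof.* For bounded $r$ we have $r^{\gamma-\gamma_c}\lesssim r^{2(s-\sigma_*)}\lesssim r^{2p(s-\sigma_*)}$. So, for radial functions $y$ supported in a fixed bounded set,
$$
\|y\|_{L^{2p}(|x|^{\gamma+1}dxdt)}\sim\|r^\alpha y\|_{L^{2p}(\mu_\gamma)}\le C\|r^{\frac d2-\sigma_*}y\|_{L^{2p}(\mu)}. \tag{6.3}
$$
Apply Lemma 4.2 to $u$. By (6.2) and (6.3), $\Box v$ has bounded support, lies in $L^2(|x|^{\gamma+1}dx\,dt)$, and satisfies $r^{d/2-\sigma_*+2}\Box v\in L^k(\mu)$.

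Approximate $\Box v$ in both norms by radial test functions $f_n$ with uniformly bounded supports. Solve $\Box v_n=f_n$ with data $(v_0,v_1)$. Lemma 3.2 and (6.3) give the required convergence of $v_n$.

Now let $K=0$. Where $|v|\le|F|$ we have $u_F=u$, and elsewhere $|u|\le2|v|$. Hence $|\Box v|\le2|u|^{p-1}|v|$, and Lemma 4.2 applies to $v$. ∎

Write $\|\Phi\|_*=\|\Phi\|_{L^2(\mu)}+\|\Phi\|_{L^{m_1}(\mu)}+\|\Phi\|_Y$. This norm also controls $\|\Phi\|_{L^m(\mu)}$.

**Lemma 6.2 (The rough component).** *Suppose that $\|(F_0,F_1)\|_{\mathcal H^s}\le A$. Then $\|\Phi\|_*\lesssim A$ in each of the following cases:*

*(a) $A\ge1$ and $K=C_0A^{m_1/(m_1-m)}$, with $C_0$ sufficiently large;*

*(b) $A$ is sufficiently small and $K=0$.*

*The constants do not depend on $u$ or $T$.*

*Proof.* Let $k=m/p$, and let $y(\tau)$ be the $L^k(\mu)$ norm of $r^{\alpha+2}\mathcal N(u_F)$ on $[0,\tau]$. It is finite and continuous, and $y(0)=0$. Lemma 3.2 gives $\|\Phi\|_*\lesssim A+y(\tau)$ on $[0,\tau]$. By definition, $r^\alpha|u_F|\le4\Phi1_{\Phi\ge K}$.

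In case (a) it follows that
$$
y^k\lesssim K^{m-m_1}\|\Phi\|_{L^{m_1}}^{m_1}\lesssim K^{m-m_1}(A+y)^{m_1}.
$$
For large $C_0$, the bound $y\le2$ implies $y\le1$. By continuity, $y(T)\le1$.

In case (b) we have $y\lesssim(A+y)^p$, and continuity gives $y(T)\lesssim A^p$. ∎

**Proposition 6.3 (Error estimate).** *Let $0<\gamma<\min(2,\delta)$ and $\gamma\ge2-2\sigma_*$. For every $\Lambda>0$,*
$$
\int\Gamma D\,d\mu_\gamma\lesssim\Lambda^{-\frac{3-p}2}\|\Phi\|_Y\mathcal B+\Big(\Lambda^{p-1}\|\min(\Phi,V)\|_{L^2(\mu_\gamma)}+K^{p-1}\|\Phi\|_{L^2(\mu_\gamma)}\Big)\mathcal B^{\frac12}.
$$
*The term containing $K$ is omitted if $K=0$.*

*Proof.* We have $G=\mathcal N(v)-\mathcal N(u)+\mathcal N(u_F)$ and $|u_F|\le4|F|$. There are three cases.

- If $|F|\le|v|$, the mean value theorem gives $|G|\lesssim|F||v|^{p-1}$.
- If $|v|<|F|$ and $\Phi\ge2K$, then $4(|F|-Kr^{-\alpha})\ge2|F|\ge|u|$. Hence $u_F=u$ and $|G|=|v|^p$.
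- If $|v|<|F|$ and $\Phi<2K$, then $|G|\lesssim|F|^p$.

Consequently $\Gamma\lesssim\min(\Phi,V)V^{p-1}+K^{p-1}\Phi$. Separating $V>\Lambda$ from $V\le\Lambda$ and using $p<3$, we get
$$
\Gamma\lesssim\Lambda^{-\frac{3-p}2}\Phi V^{\frac{p+1}2}+\Lambda^{p-1}\min(\Phi,V)+K^{p-1}\Phi. \tag{6.4}
$$
Multiply by $D$. Use Corollary 5.2 for the first term and Cauchy–Schwarz for the others. ∎

## 7. Proof of the radial theorems

By time reversal we consider only $t\ge0$. By Lemma 4.1, it suffices to bound $\|U\|_{L^m(\mu)}$ on an arbitrary compact interval of existence $[0,T]$. We may work with test data, provided the bound is uniform along an approximating sequence.

**Proof of Theorem 1.2.** Since $p>p_1$, we may take $\gamma=\gamma_c$, so that $d\mu_\gamma=d\mu\,d\omega$. Let $A=1+\|(u_0,u_1)\|_{\mathcal H^s}$. Use (6.1) with $(F_0,F_1)=(u_0,u_1)$ and with $K$ from Lemma 6.2(a). Then $\|\Phi\|_*\lesssim A$ and $E_\gamma=0$.

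Propositions 5.1 and 6.3 give
$$
\mathcal B\lesssim\int\Gamma D\,d\mu\lesssim\Lambda^{-\frac{3-p}2}A\,\mathcal B+(\Lambda^{p-1}+K^{p-1})A\,\mathcal B^{\frac12}.
$$
Choose $\Lambda=C_1A^{2/(3-p)}$ with $C_1$ large. Since $\mathcal B<\infty$, the first term can be absorbed, and
$$
\mathcal B+\int\Gamma D\,d\mu\lesssim A^C. \tag{7.1}
$$

If $s\le\frac12$, then $2\le m\le p+1$, so $\int V^md\mu\le\mathcal M$. If $s>\frac12$, then $\gamma_c<1$, and (5.2) gives
$$
\int V^md\mu\le\|V\|_{L^\infty}^{m-2}\mathcal M\lesssim A^{C'}.
$$
As $U\le\Phi+V$, the norm $\|U\|_{L^m}$ is bounded polynomially in $A$, independently of $T$. Lemma 4.1 now yields global existence, scattering and (1.3). ∎

**Proof of Theorem 1.3.** Here $s<\frac12$ and $1<\delta\le\gamma_c<2$. Fix $\gamma\in[1,\delta)$, and let $\eta>0$ be a small constant.

Choose radial test data $(v_0,v_1)$, supported in $|x|\le R$, at distance less than $\eta$ from the given data in $\mathcal H^s$. We keep $(v_0,v_1)$ fixed along the approximating sequence, so that $\|(F_0,F_1)\|_{\mathcal H^s}\le\eta$. Take $K=0$.

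By Lemma 6.2(b), $\|\Phi\|_*\lesssim\eta$. Since $\|V\|_{L^2(\mu_\gamma)}\le\mathcal B^{1/2}$, Propositions 5.1 and 6.3 give
$$
\mathcal B\lesssim E_\gamma+\big(\Lambda^{-\frac{3-p}2}\eta+\Lambda^{p-1}\big)\mathcal B .
$$
Choose first $\Lambda$ and then $\eta$ small, depending only on $d,p,\gamma$. Then $\mathcal B\lesssim E_\gamma$.

By Lemma 6.1, $r\le R+T$ on the support of $v$. Therefore
$$
\int\big(\Theta^2+V^2+V^{p+1}\big)\,d\mu\,d\omega\lesssim(R+T)^{\gamma_c-\gamma}E_\gamma. \tag{7.2}
$$
Since $2\le m\le p+1$, this bounds $\|U\|_{L^m}$ on bounded time intervals, and the solution is global. Taking $\gamma$ close to $\delta$ and using (2.1) gives (1.4). ∎

## 8. Data without symmetry in three dimensions

Let $d=3$ and $1+\sqrt2<p<3$, so that $m=p$ and $0<\beta=\frac{3-p}{p-1}<\frac1p$. Write $f^\sharp(t,r)=\sup_\omega|f(t,r\omega)|$. We measure data in the norm $\|(1-\Delta_\omega)\,\cdot\,\|_{\mathcal H^s}$. Test data are dense in this norm, because radial mollifiers and radial cutoffs commute with $\Delta_\omega$.

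**Lemma 8.1 (Radial majorant).** *Every free wave $\phi$ satisfies*
$$
\|r^\alpha\phi^\sharp\|_*\lesssim\|(1-\Delta_\omega)(\phi,\partial_t\phi)(0)\|_{\mathcal H^s}.
$$

*Proof.* It suffices to establish (3.1), with $\sigma=s$, for $\phi=e^{it|\nabla|}f$. Polar coordinates in frequency give
$$
\phi(t,x)=\int_{S^2}\partial_\tau g(t+x\cdot\theta,\theta)\,d\theta,\qquad\|g\|_{\dot H^s(\mathbb R;H^2(S^2))}\sim\|(1-\Delta_\omega)f\|_{\dot H^s}.
$$
Decompose $g=\sum g_N$ in the variable $\tau$, and put $G_N=\|g_N\|_{H^2(S^2)}+N^{-1}\|\partial_\tau g_N\|_{H^2(S^2)}$.

Fix $\omega$. Let $\bar g_N(\tau,y)$ be the integral of $g_N(\tau,\cdot)$ over the circle $\theta\cdot\omega=y$ with respect to the azimuthal angle. Then
$$
\begin{aligned}
r\phi_N(t,r\omega)&=r\int_{-1}^1(\partial_\tau\bar g_N)(t+ry,y)\,dy\\
&=\bar g_N(t+r,1)-\bar g_N(t-r,-1)-\int_{-1}^1(\partial_y\bar g_N)(t+ry,y)\,dy .
\end{aligned}
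$$
Sobolev embedding gives $|\bar g_N|+N^{-1}|\partial_\tau\bar g_N|\lesssim G_N$. The divergence theorem on the smaller cap bounded by the circle gives
$$
(1-y^2)|\partial_y\bar g_N|=\Big|\int_{\rm cap}\Delta_\theta g_N\Big|\lesssim(1-|y|)^{\frac12}G_N .
$$

Let $M$ be the Hardy–Littlewood maximal operator. Use the first formula for $r\phi_N$ when $Nr\le1$, and the second otherwise. We obtain
$$
r\phi_N^\sharp\lesssim\min(1,Nr)\big(MG_N(t-r)+MG_N(t+r)\big).
$$
By the maximal theorem and Bernstein's inequality, (3.1) holds with $h_N=N^sMG_N$ and $c_N=N^s\|g_N\|_{L^2H^2}$. ∎

We use one further linear estimate, due to Fang and Wang [10]. For free waves on $\mathbb R^{1+3}$,
$$
\|r^{\frac32-\sigma}\phi\|_{L^\ell(\mu;H^{\rho}(S^2))}\lesssim\|(\phi,\partial_t\phi)(0)\|_{\mathcal H^\sigma},\qquad2\le\ell\le\infty,\quad\rho=\sigma-\tfrac12+\tfrac1\ell\in(0,1). \tag{8.1}
$$
Define exponents and spaces by
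$$
a=\min(p,5-p),\qquad\frac{p-1}b=1-\frac2a,\qquad\frac1\ell=1-\frac{p-1}a,
$$
$$
S=L^a(\mu;L^b(S^2)),\qquad X=L^\ell(\mu;H^{1/\ell-\beta}(S^2)).
$$
Here $\frac1\ell$ equals $\frac1p$ if $p\le\frac52$, and $\frac{2(3-p)}{5-p}$ otherwise. In both cases $\beta<\frac1\ell<\frac12$. The inequality $a\le5-p$ is equivalent to $\frac{p-1}b\le\frac1{2\ell}$.

The uniqueness class in Theorem 1.4 consists of the solutions with $r^\alpha u\in S\cap X$ on compact time intervals.

**Proof of Theorem 1.4.**

*Step 1: a priori bounds.* For test data, (1.1) has a global classical solution [14]. Solve (6.1) by Picard iteration in bounded continuous functions. Then $\Box v$ is continuous and compactly supported on $[0,T]\times\mathbb R^3$. Approximating it uniformly shows that $v$ is $\gamma$-regular. The support statement in Lemma 6.1 also holds, since the potential is now bounded.

The forward fundamental solution is positive. Hence $F^\sharp$ is at most the radial majorant of the free evolution of $(F_0,F_1)$, plus the radial Duhamel integral of $\mathcal N(u_F)^\sharp$. By Lemmas 8.1 and 3.2, the proof of Lemma 6.2 applies with $\Phi=r^\alpha F^\sharp$ and forcing $\mathcal N(u_F)^\sharp$.

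The pointwise bound (6.4) remains true for this larger $\Phi$, and (5.1) and Corollary 5.2 did not use symmetry. The arguments of Section 7 therefore give (7.1) if $p>p_1$, and (7.2) otherwise.

Let $\nu=(p+1)/b$, so that $\frac1a=\frac{1-\nu}2+\frac\nu{p+1}$. On $S^2$, the Gagliardo–Nirenberg inequality reads $\|f\|_{L^b}\lesssim\|f\|_{H^1}^{1-\nu}\|f\|_{L^{p+1}}^\nu$. With Hölder's inequality it bounds $\|r^\alpha v\|_S$ by a power of the integral in (7.2). Also $\|r^\alpha F\|_S\lesssim\|\Phi\|_*$, because $2<a\le p$.

Thus $\|r^\alpha u\|_S$ is bounded on $[0,T]$, uniformly along test data converging to the given data. If $p>p_1$, the bound does not depend on $T$.

*Step 2: passage to the limit.* Apply (8.1) with exponents $(s,\ell)$, and its dual with exponents $(1-s,\infty)$. By Minkowski's inequality,
$$
\|(y,\partial_ty)\|_{C_t\mathcal H^s}+\|r^\alpha y\|_X\lesssim\|(y,\partial_ty)(0)\|_{\mathcal H^s}+\|r^{\alpha+2}\Box y\|_{L^1(\mu;H^{-\beta})}.
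$$
On $S^2$ we have $H^{1/\ell-\beta}\subset L^{q_1}$ and $L^{q_2}\subset H^{-\beta}$, where $\frac1{q_2}=\frac{1+\beta}2$ and $\frac1{q_1}=\frac1{q_2}-\frac1{2\ell}$. Since $\frac{p-1}b\le\frac1{2\ell}$, Hölder's inequality gives
$$
\|r^{\alpha+2}(\mathcal N(u)-\mathcal N(u'))\|_{L^1(\mu;H^{-\beta})}\lesssim\big(\|r^\alpha u\|_S+\|r^\alpha u'\|_S\big)^{p-1}\|r^\alpha(u-u')\|_X. \tag{8.2}
$$

Divide time into intervals where the $S$ norms are small. It follows that solutions depend on their data in a Lipschitz way, in $C_t\mathcal H^s$ and in the weighted $X$ norm, with a constant determined by their $S$ norms. This proves uniqueness.

By Step 1, it also shows that the approximating solutions form a Cauchy sequence. Their limit satisfies $r^\alpha u\in S$ by Fatou's lemma, and solves (1.1) by (8.2).

If $p>p_1=\frac{1+\sqrt{17}}2$, all these bounds hold on $\mathbb R$. Then (8.2) with $u'=0$ gives $\mathcal N(u)\in L^1_t\dot H^{s-1}$, so $u$ scatters. ∎
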